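\documentclass[11pt]{amsart}
\usepackage{amssymb}

\def\re{{\mathbb R}}
\def\bk{{\mathbf k}}
\def\one{{\mathbf 1}}
\def\bK{{\mathbf K}}
\def\bC{{\mathbf C}}
\def\bu{{\mathbf u}}
\def\cC{{\mathcal C}}
\def\cG{{\mathcal G}}
\def\cI{{\mathcal I}}
\def\cK{{\mathcal K}}
\def\cN{{\mathcal N}}
\def\cT{{\mathcal T}}
\def\tM{{\widetilde M}}
\def\hZ{{\widehat Z}}
\def\hD{{\widehat D}}
\def\a{\alpha}
\def\e{\varepsilon}
\def\ga{\gamma}
\def\Ga{\Gamma}
\def\la{\lambda}
\def\si{\sigma}
\def\Si{\Sigma}
\DeclareMathOperator{\msupp}{SS}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\id}{id}

\theoremstyle{plain}
\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem{MainCor}[MainThm]{Corollary}
\newtheorem{MainProp}[MainThm]{Proposition}
\swapnumbers
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\numberwithin{equation}{section}

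\title[Periodic orbits on almost all energy levels]
{Periodic orbits on almost all energy levels for non-convex
Hamiltonians on cotangent bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that almost every non-empty energy level of a proper
Hamiltonian on $T^*M$ contains a periodic orbit, provided that the
closed manifold $M$ has what we call a two-ended homotopy class.
Nothing is assumed about the shape or the position of the levels.
This gives the almost existence theorem and the Weinstein conjecture
in the cotangent bundle of every closed orientable prime 3-manifold
which is not hyperbolic, and of every closed aspherical manifold whose
fundamental group has a codimension one subgroup with non-trivial
center.

The proof extends Ma\~n\'e's critical value of the universal cover to
all proper Hamiltonians. Almost every level below it has a
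contractible periodic orbit, and almost every level above it has a
periodic orbit in each two-ended class.
\end{abstract}

\maketitle

\section{Introduction}

Contreras~\cite{Con} showed that a convex Hamiltonian on the cotangent
bundle of a closed manifold has periodic orbits on almost all of its
energy levels. His proof divides the energies at Ma\~n\'e's critical
value of the universal cover. Below this value the free time action
functional has a mountain pass. Compactness can only be lost through
the period, and Struwe's monotonicity argument controls the period for
almost every energy. Above this value one can minimize the action in a
non-trivial homotopy class.

Here we carry this scheme over to Hamiltonians which are merely
proper, and apply it to the almost existence problem for arbitrary
compact hypersurfaces in $T^*M$. We solve that problem for a large
class of aspherical manifolds $M$. We do not solve it for all $M$;
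hyperbolic manifolds of dimension at least three are not covered.

\subsection{The almost existence problem.}\quad

Let $M$ be a closed connected Riemannian manifold of dimension
$n\ge2$, with universal cover $\tM$. Let $H:T^*M\to\re$ be smooth and
proper. As $T^*M$ has one end, we may change the sign of $H$ and assume
that it is bounded below. The Hamiltonian equations are $\dot x=H_p$,
$\dot p=-H_x$. A {\it periodic orbit} is a non-constant periodic
solution together with one of its periods. Its {\it class} is the free
homotopy class of its projection to $M$.

We say that {\it almost existence holds in $T^*M$} if, for every such
$H$, the level $[H=k]$ contains a periodic orbit for Lebesgue almost
every $k>\min H$. The corresponding statement in $\re^{2n}$ is the
theorem of Hofer, Zehnder and Struwe~\cite{HZ,Str}. Almost existence
implies the Weinstein conjecture for all closed hypersurfaces of
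contact type in $T^*M$.

Earlier results are of two kinds. The first kind restricts the
hypersurface. Hofer and Viterbo~\cite{HV} treat hypersurfaces which
enclose the zero section, and Biran, Polterovich, Salamon~\cite{BPS}
and Weber~\cite{Web} find non-contractible orbits on them.
Schlenk~\cite{Sch} treats stably displaceable hypersurfaces. Barraud,
Damian, Humili\`ere and Oancea~\cite{BDHO} treat domains carrying a
cycle of suitable degree over a manifold which is not aspherical.

The second kind restricts the manifold. Viterbo~\cite{Vit} proved the
Weinstein conjecture in $T^*M$ for simply connected $M$. Almost
existence holds whenever the disc bundle $D^*M$ has finite
Hofer--Zehnder capacity. This is known if $M$ has a circle action with
non-contractible orbits (Irie~\cite{Irie}), if the Hurewicz map on
$\pi_2(M)$ is non-zero (Albers, Frauenfelder, Oancea~\cite{AFO}), and
if $M$ is rationally inessential (Frauenfelder, Pajitnov~\cite{FP}).
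These criteria give nothing for an aspherical manifold whose finite
covers have centerless fundamental groups. Finiteness of the capacity
is listed as open in~\cite{Open}, already for surfaces of genus at
least two.

\subsection{Two-ended homotopy classes.}\quad

Let $\varpi:X\to M$ be a connected covering and let $g$ be a central
element of $\pi_1(X)$. Then $g$ determines a homotopy class of loops
based at $x$, for every $x\in X$. A non-trivial free homotopy class $\a$
of loops in $M$ is called {\it two-ended} if $\a=\varpi_*g$ for some
such pair $(X,g)$ with the following properties.
\begin{itemize}
\item $X=X^+\cup X^-$, where $X^\pm$ are closed, connected,
      non-compact domains with smooth boundary, and $K=X^+\cap X^-$ is
      compact.
\item $K$ contains a smooth loop representing $g$.
\item On a neighbourhood of $K$ there is a smooth family of loops
      $h_x:[0,1]\to X$, such that $h_x$ is based at $x$ and represents
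      $g$.
\end{itemize}
On an orientable surface of positive genus every non-trivial class is
two-ended, with $X$ an annulus.

\begin{MainThm}\label{AE}
If $M$ has a two-ended homotopy class, then almost existence holds in
$T^*M$.
\end{MainThm}

\begin{MainCor}\label{EX}
Almost existence holds in $T^*M$ in each of the following cases.
\begin{enumerate}
\item $M$ is aspherical and $\pi_1(M)$ has a subgroup $\Ga$ with
      non-trivial center such that $\tM/\Ga$ has at least two ends.
\item Some covering of $M$ contains a closed, connected, two-sided,
      $\pi_1$-injective hypersurface $N$ which is aspherical and whose
      fundamental group has non-trivial center.
\item $M$ is the product of an orientable surface of positive genus
      and an arbitrary closed manifold.
\item $M$ is an orientable prime 3-manifold which is not hyperbolic.
\end{enumerate}
\end{MainCor}

Examples outside the scope of the criteria quoted above are Sol
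manifolds, graph manifolds with a non-trivial torus decomposition,
mapping tori of hyperbolic automorphisms of tori, doubles of cusped
hyperbolic manifolds, and products of hyperbolic surfaces.

\subsection{The critical energy value.}\quad

In Section~\ref{sBelow} we associate to every proper $H$ a number
$c(H)$, with
$$
\min H\;\le\; c(H)\;\le\;\max_{x\in M}H(x,0).
$$
Theorem~\ref{AE} is a consequence of the following statement, in which
$M$ is arbitrary.

\begin{MainThm}\label{CV}\quad
\begin{enumerate}
\item For almost every $k\in\,]\min H,c(H)[$ the level $[H=k]$ contains
      a periodic orbit which is contractible in $M$.
\item For almost every $k>c(H)$ the level $[H=k]$ contains a periodic
      orbit in every two-ended class.
\end{enumerate}
\end{MainThm}

Thus, over an orientable surface of positive genus, almost every level
has either a contractible periodic orbit or periodic orbits in all
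non-trivial classes.

\begin{MainProp}\label{Mane}
If $H$ is fiberwise strictly convex and superlinear, with Lagrangian
$L$, then $c(H)$ is Ma\~n\'e's critical value $c_u(L)$ of the universal
cover.
\end{MainProp}

A symplectic interpretation of $c_u(L)$ in terms of Rabinowitz Floer
homology was proposed by Cieliebak, Frauenfelder and
Paternain~\cite{CFP}.

We outline the proof of Theorem~\ref{CV}. Suppose that a set of levels
of positive measure has no periodic orbit in a class $\a$. A form of
Struwe's argument, familiar from the theory of the Hofer--Zehnder
capacity, gives an increasing family of reparametrizations $G_\la$ of
$H$ with no essential periodic orbits in that class. The parameter
$\la$ plays the role of the free time. Without convexity there is no
Lagrangian functional, so we encode the action of $G_\la$ in a sheaf
and integrate over $\la$. The singularities of the resulting sheaf
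$\cK$ come from limits of Palais--Smale sequences of the free time
action. The construction of $\cK$ is that of the microlocal projectors
of Tamarkin~\cite{Tam} and Chiu~\cite{Chiu}; see~\cite{KSZ} for their
relation with symplectic cohomology.

If $\a$ is trivial, the absence of such sequences yields a sheaf $F$
which lives in a sublevel of $H$ and is not torsion. Such sheaves
replace the subsolutions of the Hamilton--Jacobi equation, and $c(H)$
is the energy at which they appear.

The main new step replaces minimization above $c(H)$. Transport along
a loop in the class $\a$ is an invertible operator $P$ on a stalk of
$F$. Invertibility of non-contractible classes is also the basis of
Irie's argument~\cite{Irie}, where the loops are defined over all of
$M$. Here they are only defined near $K$. If there are no orbits in the
class $\a$, then $P$ splits as a sum $B^++B^-$, with one summand coming
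from each side $X^\pm$. The two summands commute, and both have
spectral radius zero because they decay at infinity. This is impossible
for an invertible $P$.

\subsection{Contact type energy levels.}\quad

A closed hypersurface is {\it stable} if it is one of the leaves of a
foliated tubular neighbourhood whose leaves have conjugate
characteristic foliations. Hypersurfaces of contact type are
stable~\cite{HZ}.

\begin{MainCor}\label{WC}
Let $\Si\subset T^*M$ be a closed connected stable hypersurface. Either
$\Si$ has a closed characteristic which is contractible in $M$, or it
has one in every two-ended class. For the manifolds of
Theorem~\ref{AE} and Corollary~\ref{EX}, $\Si$ always has a closed
characteristic.
\end{MainCor}

The contact form need not extend to a global primitive of the
symplectic form, and $\Si$ need not enclose the zero section. For $n=2$
the existence of one closed characteristic on a contact type
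hypersurface also follows from Taubes' theorem~\cite{Tau}.

Our method does not bound the Hofer--Zehnder capacity of $D^*M$.
Moreover, item~(2) of Theorem~\ref{CV} is false for general non-trivial
classes, even on hyperbolic 3-manifolds. We leave open the following.

{\it Question:} If $M$ is hyperbolic and $n\ge3$, does almost every
level above $c(H)$ contain a periodic orbit in some class?

\medskip

Section~\ref{sSh} collects the facts about sheaves that we use. The
sheaf $\cK$ is built in Section~\ref{sFT}. Sections~\ref{sBelow}
and~\ref{sAbove} deal with the levels below and above the critical
value. Theorems~\ref{AE} and~\ref{CV} and their corollaries are proved
in Section~\ref{sProofs}. Appendix~\ref{aConvex} contains the proof of
Proposition~\ref{Mane}, and Appendix~\ref{aEx} the example just
mentioned.

\section{Sheaves, torsion and transport.}\label{sSh}

\subsection{Notation.}\quad

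We use sheaves of vector spaces over $\bk=\mathbb Z/2$, so that signs
and orientations play no role. We work in the unbounded derived
category $D(\cdot)$, and all functors are derived. The microlocal
results quoted from~\cite{KS,GKS,GS} are stated there for bounded or
locally bounded complexes; for the removal of this restriction
see~\cite{RS}.

We write $\msupp$ for the microsupport. We use the standard estimates
for proper direct images, for non-characteristic inverse images and for
tensor products \cite[5.4.4, 5.4.13, 5.4.14]{KS}. The microsupport of
a direct sum lies in the closure of the union of the microsupports.

Let $Y$ be locally compact and let $t$ be the coordinate on the second
factor of $Y\times\re$. Denote by $*$ the convolution in $t$, with
proper supports, and let $\one=\bk_{Y\times[0,\infty[}$. The
{\it Tamarkin category} $\cT(Y)$ consists of the objects
$F\in D(Y\times\re)$ for which $F*\one\to F$ is an
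isomorphism~\cite{Tam,GS}. For a map $f$ we write $f^*$, $f_!$, $f^!$
for the functors induced by $f\times\id_\re$. The functors $f^*$ and
$f_!$ preserve Tamarkin categories. In particular $F\in\cT(Y)$ has
{\it stalks} $F_y\in\cT(pt)$, and a direct image
$\Ga_c(Y;F)\in\cT(pt)$.

Let $T_a$ be the translation by $a$ in $t$. For $a\ge0$ the restriction
$\bk_{[0,\infty[}\to\bk_{[a,\infty[}$ induces a natural morphism
$\tau_a:F\to T_aF$. For $A\in\cT(pt)$ the definitions give
\begin{align}
A_t&=\Ga_c\big(\,]-\infty,t];A\big),\label{stalk}\\
\Hom(\one,T_{-a}A)&=H^0\big(\re,\,]-\infty,a[\,;A\big).\label{hom}
\end{align}
In both formulas the morphisms $\tau$ are the restriction maps. A
constant sheaf on $]-\infty,t]$ has no cohomology with compact
supports. So by~\eqref{stalk},
\begin{equation}\label{locconst}
\text{if $A$ is locally constant on $]-\infty,b[$, then it vanishes
there.}
\end{equation}

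If $Y$ is a manifold, we write covectors on $Y\times\re$ as $(p,\eta)$,
with $p\in T^*Y$ and $\eta$ dual to $t$. Objects of $\cT(Y)$ have their
microsupport in $[\eta\ge0]$. For a smooth function $u$ on $Y$, the
non-zero covectors in $\msupp(\bk_{[t+u\ge0]})$ are the positive
multiples of $(du,1)$ along $t=-u$.

\subsection{Torsion.}\quad

An object $F$ is {\it torsion} if $\tau_a:F\to T_aF$ vanishes for some
$a$. Torsion objects are stable under cones, direct summands, $f^*$ and
$f_!$. Let $\cT_\infty(Y)$ be the category with the objects of $\cT(Y)$
and the morphisms
$$
\Hom_\infty(E,F)=\varinjlim_{a\to+\infty}\Hom(E,T_aF).
$$
A morphism with torsion cone is invertible in $\cT_\infty(Y)$, and an
object is zero in $\cT_\infty(Y)$ exactly when it is
torsion~\cite[\S6]{GS}.

For $A,A'\in\cT(pt)$ and $\phi\in\Hom_\infty(A,A')$ define
$$
\nu(\phi)=\inf\{\,a\in\re\;|\;\phi\text{ is represented by a morphism }
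A\to T_aA'\,\}\in[-\infty,\infty[.
$$
Then $\nu(\phi\psi)\le\nu(\phi)+\nu(\psi)$ and
$\nu(\phi+\psi)\le\max\{\nu(\phi),\nu(\psi)\}$.

\begin{Lemma}\label{norm1}
If $A\in\cT(pt)$ is not torsion, then $\nu(\id_A)=0$.
\end{Lemma}

\begin{proof}
Suppose that $y:A\to T_{-\delta}A$ represents the identity, with
$\delta>0$. Let $z=\tau_\delta\circ y:A\to A$. Then
$\tau_c\circ(1+z)=0$ for some $c\ge0$. Since $\tau$ is natural, $z^j$
factors through $\tau_{j\delta}:A\to T_{j\delta}A$. By~\eqref{stalk},
each class in $H^*(A_t)$ has compact support in $]-\infty,t]$, so it is
killed by $\tau_{j\delta}$ for large $j$. Hence $z$ is locally
nilpotent on $H^*(A_t)$ for every $t$, and $1+z$ is an isomorphism.
Therefore $\tau_c=0$, a contradiction.
\end{proof}

\begin{Lemma}\label{decay}
Let $E\in\cT(Y)$ and $b\in\Hom_\infty(\one,\Ga_c(Y;E))$. Let
$b_y\in\Hom_\infty(\one,E_y)$ be the restriction of $b$ to $y\in Y$.
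For every $a>0$ there is a compact set outside which $\nu(b_y)\le-a$.
\end{Lemma}

\begin{proof}
Translating $E$ changes all the $\nu(b_y)$ by the same constant. So we
can assume that $b$ is a morphism $\one\to B:=\Ga_c(Y;E)$.
By~\eqref{hom}, $b\in H^0(\re,\,]-\infty,0[\,;B)$. Consider its image
in
$$
H^0\big(\,]-\infty,a],\,]-\infty,-1];B\big)
=H^0_c\big(\,]-1,a];B\big)=H^0_c\big(Y\times\,]-1,a];E\big).
$$
This class has compact support. So it restricts to zero on
$\{y\}\times\,]-1,a]$ for all $y$ outside a compact set. For such $y$,
the class $\tau_1b_y\in H^0(\re,\,]-\infty,-1[\,;E_y)$ restricts to
zero on the pair $(\,]-\infty,a[\,,\,]-\infty,-1[\,)$. By the exact
sequence of a triple it comes from
$H^0(\re,\,]-\infty,a[\,;E_y)=\Hom(\one,T_{-a}E_y)$.
\end{proof}

\subsection{Transport.}\quad

Let $Y$ be a manifold. We call $F\in\cT(Y)$ {\it Lipschitz} if, locally
on $Y$, there is a constant $C$ such that
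$\msupp(F)\subset[\,|p|\le C\eta\,]$. Every smooth map $f:Y'\to Y$ is
non-characteristic for such an $F$. Hence $f^*F$ is Lipschitz, and the
natural morphism
\begin{equation}\label{purity}
f^*F\,[\dim Y'-\dim Y]\longrightarrow f^!F
\end{equation}
is an isomorphism \cite[5.4.13]{KS}.

We need the following result of Guillermou and Schapira
\cite[\S6]{GS}. Let $J\supset[0,1]$ be an open interval and let
$E\in\cT(V\times J)$. Suppose that $|\si|\le C\eta$ on $\msupp(E)$,
where $\si$ is dual to the coordinate on $J$. Let
$q:V\times[0,1]\to V$ be the projection. Then the two restriction
morphisms
\begin{equation}\label{GStors}
E|_{V\times\{0\}}\longleftarrow q_!\big(E|_{V\times[0,1]}\big)
\longrightarrow E|_{V\times\{1\}}
\end{equation}
have torsion cones.

By a smooth map on a compact subset of a manifold we mean the
restriction of a smooth map defined on a neighbourhood of it.

\begin{Lemma}\label{homotopy}
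Let $F\in\cT(Y)$ be Lipschitz, let $Q$ be a compact subset of a
manifold, and let $c:Q\times[0,1]\to Y$ be smooth. Write
$c_r=c(\cdot,r)$ and let $q:Q\times[0,1]\to Q$ be the projection. There
is a unique morphism $q^*c_0^*F\to c^*F$ in $\cT_\infty(Q\times[0,1])$
which is the identity over $r=0$. It is an isomorphism.
\end{Lemma}

\begin{proof}
Pull $F$ back by the map $(x,r,v)\mapsto c(x,rv)$. The result is
Lipschitz, with a uniform constant near $Q\times[0,1]^2$.
Apply~\eqref{GStors} in the variable $v$. It shows that $q^*c_0^*F$ and
$c^*F$ are isomorphic in $\cT_\infty(Q\times[0,1])$. The functor $q^*$
is fully faithful. So restriction to $r=0$ is a bijection
$\Hom_\infty(q^*E,q^*E')\to\Hom_\infty(E,E')$ for all $E,E'\in\cT(Q)$.
The lemma follows.
\end{proof}

The restriction to $r=1$ of this morphism is the {\it transport}
$P_c:c_0^*F\to c_1^*F$. It is invertible in $\cT_\infty(Q)$. The
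bijection in the proof gives the following properties.
\begin{itemize}
\item[(T1)] Let $(F,c)$ and $(F',c')$ be as in the lemma, with the same
$Q$. Every morphism $c_0^*F\to c_0'^*F'$ in $\cT_\infty$ extends
uniquely to a morphism $c^*F\to c'^*F'$. The values of the extension at
$r=0$ and $r=1$ are intertwined by $P_c$ and $P_{c'}$.
\item[(T2)] Transport commutes with restriction to points of $Q$. The
transport $P_\ga:F_{\ga(0)}\to F_{\ga(1)}$ along a smooth path depends
only on its homotopy class with fixed endpoints.
\end{itemize}
For the second part of (T2) take $Q=[0,1]$ to be the parameter of the
homotopy. Then $P_c$ is a morphism between two constant objects on
$Q$, so it has the same value at both ends.

In particular, if $Y$ is connected and one stalk of $F$ is torsion,
then all of them are.

\begin{Lemma}\label{global}
If $F\in\cT(M)$ is Lipschitz and its stalks are torsion, then
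$\Ga_c(M;F)$ is torsion.
\end{Lemma}

\begin{proof}
Cover $M$ by finitely many closed coordinate balls. Apply
Lemma~\ref{homotopy} to a contraction of a ball. It shows that $F$ is
torsion on the ball, and hence on every closed subset of it. Now use
the Mayer--Vietoris triangles of the covering.
\end{proof}

\section{The sheaf of the free time action.}\label{sFT}

\subsection{The monotonicity argument.}\quad

Let $\a$ be a free homotopy class, possibly trivial, and let
$\min H<k_0<k_1$. We say that $\a$ is {\it missing between $k_0$ and
$k_1$} if the set of regular values $k\in\,]k_0,k_1[$ for which $[H=k]$
has no periodic orbit in the class $\a$ has positive measure. We assume
this throughout the section. Fix $R$ such that
$[H\le k_1]\subset[\,|p|<R\,]$. Fix also a smooth non-decreasing
function $W$ with $W(r)=1$ for $r\le R$ and $W(r)=r/2R$ for $r\ge3R$.

\begin{Lemma}\label{slow}
There is a smooth family of pairwise Poisson commuting functions
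$D_\la:T^*M\to[0,\infty[$, $\la\in\re$, with the following properties.
Write $G_\la=\int_0^\la D_\mu\,d\mu$.
\begin{enumerate}
\item $D_\la=0$ on $[H\le k_0]$.
\item $D_\la=W(|p|)\ge1$ on $[H\ge k_1]$.
\item If $\la\ge0$, every 1-periodic solution of $G_\la$ in the class
      $\a$ on which $D_\la<1$ is constant.
\end{enumerate}
\end{Lemma}

\begin{proof}
For a regular value $k$ let $\Theta(k)\in\,]0,\infty]$ be the infimum
of the periods of the periodic orbits on $[H=k]$ in the class $\a$. The
regular values form an open set, and $\Theta$ is lower semicontinuous
on it by the Arzel\`a--Ascoli theorem. Choose a compact set
$S\subset\,]k_0,k_1[$ of regular values, of measure $m>0$, on which
$\Theta=\infty$. For $j\ge0$ the set
$$
O_j=\{\,k\in\,]k_0,k_1[\text{ regular}\;|\;\Theta(k)>2(j+1)/m\,\}
$$
is an open neighbourhood of $S$. Hence there are smooth functions
$\psi_j$ with compact support in $O_j$, with $0\le\psi_j\le1/m$ and
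$\int\psi_j=1$. Let $\Psi_j(k)=\int_{-\infty}^k\psi_j$.

Let $\{\rho_j\}_{j\ge0}$ be a partition of unity on $\re$ such that
$\supp\rho_0\subset\,]-\infty,1[$ and $\supp\rho_j\subset\,]j-1,j+1[$
for $j\ge1$. Define
$$
D_\la=\sum_j\rho_j(\la)\,\Psi_j(H)+W(|p|)-1.
$$
Items (1) and (2) are clear. The functions $\Psi_j(H)$ are constant on
$[\,|p|\ge R\,]$ and $W(|p|)$ is constant on $[\,|p|\le R\,]$. So the
$D_\la$ commute.

A solution as in (3) lies in $[H<k_1]$. There $G_\la=f_\la(H)$, where
$$
f_\la=\sum_j\chi_j(\la)\,\Psi_j,\qquad
\chi_j(\la)=\int_0^\la\rho_j\in[0,2].
$$
If the solution is not constant, it reparametrizes a periodic orbit of
$H$ on a level $k$, in the class $\a$, with period $f_\la'(k)>0$. Let
$J$ be the largest index with $\chi_J(\la)\psi_J(k)\ne0$. Then
$k\in O_J$ and $f'_\la(k)\le2(J+1)/m<\Theta(k)$, a contradiction.
\end{proof}

\subsection{The kernel.}\quad

Let $\cG=(\tM\times\tM)/\pi_1(M)$ be the manifold of homotopy classes
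of paths in $M$. Let $\partial_0,\partial_1:\cG\to M$ be the initial
and the final point, and let $\e:M\to\cG$ be the embedding by constant
paths. The map $(\partial_0,\partial_1)$ is a covering of $M\times M$.
The submanifold $\cI=[\partial_0=\partial_1]$ is a covering of $M$. It
has one component $\cI_\a$ for each free homotopy class $\a$, and the
component of the trivial class is $\e(M)$. For $E\in\cT(\cG)$ and
$F\in\cT(M)$ put
$$
E\circ F=\partial_{1!}\,(E*\partial_0^*F),
\qquad\text{so that}\qquad \e_!\one\circ F=F.
$$
Let $\hZ_k\subset T^*(M\times\re)$ be the closed cone formed by the
zero covectors and the covectors $(p,\eta)$ with $\eta>0$ and
$H(p/\eta)\le k$.

Define $\hD_\la(p,\eta)=|\eta|\,D_\la(p/|\eta|)$. This function equals
$|p|/2R$ where $|p|\ge3R|\eta|$. So it extends smoothly to the
complement of the zero section of $T^*(M\times\re)$. It generates a
homogeneous Hamiltonian isotopy with time $\la$. The isotopy is defined
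for all $\la$, because $M$ is compact and $\hD_\la$ does not depend on
$t$. Since the $D_\la$ commute, on $[\eta>0]$ the isotopy at time $\la$
lifts the time one map of $G_\la$, and it decreases $t$ by the
{\it action} $\int_0^1(p\,\dot x-G_\la)$ of the solution.

We write covectors on $\cG\times\re_\la\times\re_t$ as
$(-p',p,\si,\eta)$, where $p'$ lies over the initial point, $p$ over
the final point, and $\si$ is dual to $\la$. The quantization theorem
of Guillermou, Kashiwara and Schapira takes the following form.

\begin{Proposition}\label{GKSprop}
There is $\bK\in\cT(\cG\times\re_\la)$ such that:
\begin{enumerate}
\item $\bK|_{\la=0}=\e_!\one$.
\item Each non-zero covector of $\msupp(\bK)$ over $(\ga,\la,t)$
satisfies $\eta\ge0$, $(p,\eta)\ne0$ and
$\si=-\hD_\la(p,\eta)=-\hD_\la(p',\eta)$. If $\eta>0$, there is a
solution of $G_\la$, defined on $[0,1]$, from $p'/\eta$ to $p/\eta$,
with action $-t$, whose projection represents $\ga$.
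\item Over a bounded interval of $\la$, the support of $\bK$ projects
into a compact subset of $\cG$.
\item If $F\in\cT(M)$ and $\msupp(F)\subset\hZ_{k_0}$, then the family
$\bK\circ F\in\cT(M\times\re_\la)$ is constant in $\la$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Apply \cite[Thm.~3.7]{GKS} to the lift of the isotopy to
$\tM\times\re$. It gives a kernel, unique up to a unique isomorphism,
which is the constant sheaf on the diagonal at $\la=0$ and whose
microsupport off the zero section lies in the Lagrangian trace of the
isotopy. By uniqueness the kernel depends only on the difference of the
two $t$-coordinates, as in \cite[\S2]{GS}, and it is equivariant under
$\pi_1(M)$. So it descends to $\cG\times\re_\la\times\re_t$. Let $\bK$
be its convolution with $\bk_{[0,\infty[}$. This gives (1) and (2).

The isotopy moves base points with bounded speed on bounded intervals
of $\la$. Away from the paths that it reaches, $\bK$ is constant in
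$\la$ and is zero at $\la=0$. This gives (3).

Finally, $\hD_\la$ and its Hamiltonian vector field vanish on
$\hZ_{k_0}$. By \cite[Prop.~3.12]{GKS}, $\msupp(\bK\circ F)$ is
contained in $[\si=0]$. So (4) follows from \cite[5.4.5]{KS}.
\end{proof}

\subsection{Integration over the free time.}\quad

For $E\in D(V\times\re_\la)$ let $q:V\times\re_\la\to V$ be the
projection and put
$$
E_\infty=q_!\,(E\otimes\bk_{[\la>0]})\,[1].
$$

\begin{Lemma}\label{PS}
Let $V$ be a manifold and suppose that $\msupp(E)\subset[\si\le0]$.
Every point of $\msupp(E_\infty)$ is the limit of a sequence
$z_j\in T^*V$ for which there are $\la_j\ge0$ and $\si_j\to0$ with
$(z_j,\la_j,\si_j)\in\msupp(E)$.
\end{Lemma}

\begin{proof}
The microsupport of $\bk_{[\la>0]}$ lies in $[\si\le0]$. By the
estimate for tensor products, every covector $(z,\la,\si')$ in
$\msupp(E\otimes\bk_{[\la>0]})$ has $\la\ge0$ and $\si'\le\si\le0$ for
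some $(z,\la,\si)\in\msupp(E)$. Tamarkin's estimate for non-proper
direct images (\cite{Tam}, \cite[Thm.~1.16]{GS}) says that every point
of $\msupp(q_!E')$ is a limit of points $z_j$ with
$(z_j,\la_j,\si'_j)\in\msupp(E')$ and $\si'_j\to0$. Apply it to
$E'=E\otimes\bk_{[\la>0]}$.
\end{proof}

Define
$$
\cK=\bK_\infty\in\cT(\cG).
$$
The triangle $\bk_{[\la>0]}\to\bk_{[\la\ge0]}\to\bk_{[\la=0]}$ gives a
triangle
\begin{equation}\label{unit}
q_!\,(\bK\otimes\bk_{[\la\ge0]})\longrightarrow\e_!\one
\overset{u}\longrightarrow\cK.
\end{equation}

\begin{Proposition}\label{Kprop}\quad
\begin{enumerate}
\item On $\msupp(\cK)$ both $(p,\eta)$ and $(p',\eta)$ belong to
      $\hZ_{k_1}$. In particular $\cK$ is Lipschitz.
\item If $F\in\cT(M)$ and $\msupp(F)\subset\hZ_{k_0}$, then $u$ induces
      an isomorphism $F\to\cK\circ F$.
\item Let $\iota:X\to\cI_\a\subset\cG$ be a covering of $\cI_\a$ and
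      let $\cC=\Ga_c(X;\iota^*\cK)$. If $\a$ is non-trivial, then
      $\cC=0$. If $\a$ is trivial, then $\cC$ is supported in
      $[t\ge0]$.
\end{enumerate}
\end{Proposition}

\begin{proof}
(1). On the open subset $[\eta\ge0]\setminus\hZ_{k_1}$ of $[\eta\ge0]$
the function $\hD_\la$ is positive, continuous and independent of
$\la$. Now use Lemma~\ref{PS} and Proposition~\ref{GKSprop}(2).

(2). Compose the first term of~\eqref{unit} with $F$. By
Proposition~\ref{GKSprop}(4) the result is
$F\otimes\Ga_c([0,\infty[\,;\bk)=0$.

(3). By base change $\cC=\bC_\infty$, where $\bC\in\cT(\re_\la)$ is the
direct image of $\bK|_{\cI_\a}\otimes\iota_!\bk_X$ along $\cI_\a$. The
restriction to $\cI_\a$ is non-characteristic. Indeed, conormal vectors
to $\cI_\a\times\re^2$ have $\eta=\si=0$, whereas a non-zero covector
of $\msupp(\bK)$ with $\eta=0$ has $\si=-|p|/2R\ne0$. The sheaf
$\iota_!\bk_X$ is locally constant on $\cI_\a$. The direct image is
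proper on the support, by Proposition~\ref{GKSprop}(3).

Therefore every covector of $\msupp(\bC)$ comes from a covector of
$\msupp(\bK)$ over $\cI_\a$ with $p=p'$. In particular $\si\le0$ on
$\msupp(\bC)$. If $\eta>0$, there is a 1-periodic solution $z$ of
$G_\la$ in the class $\a$, with action $-t$, such that
$\si=-\eta\,D_\la(z)$.

Suppose that $\msupp(\cC)$ contains a covector with $\eta>0$ over $t$.
By Lemma~\ref{PS} there are $\la_j\ge0$ and 1-periodic solutions $z_j$
of $G_{\la_j}$ in the class $\a$ such that
$$
\int_0^1(p\,\dot x-G_{\la_j})\Big|_{z_j}\longrightarrow-t,
\qquad D_{\la_j}(z_j)\longrightarrow0.
$$
This is a Palais--Smale sequence for the action with free parameter
$\la$. By Lemma~\ref{slow}(3), $z_j$ is constant for large $j$. Hence
$\a$ is trivial and $t=\lim G_{\la_j}(z_j)\ge0$.

Since $\msupp(\cC)\subset[\eta\ge0]$, we conclude that $\cC$ is locally
constant on $]-\infty,0[$, and on all of $\re$ if $\a$ is non-trivial.
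Now apply~\eqref{locconst}.
\end{proof}

Write $\cN=\cK[-n]$. Since $\cK$ is Lipschitz, \eqref{purity} gives
$\e^*\cN\simeq\e^!\cK$. So the morphism $u$ is adjoint to a section
\begin{equation}\label{section}
\bu:\one\longrightarrow\e^*\cN\qquad\text{in }\cT(M).
\end{equation}

\section{Levels below the critical value.}\label{sBelow}

We call $k$ {\it supercritical} if there is $F\in\cT(M)$ with
$\msupp(F)\subset\hZ_k$ whose stalks are not torsion. Such an $F$ is
Lipschitz. Every number larger than a supercritical one is
supercritical. Define
$$
c(H)=\inf\{\,k\in\re\;|\;k\text{ is supercritical}\,\}.
$$
The object $F=\one$ shows that $c(H)\le\max_xH(x,0)$. If $k<\min H$,
then $\hZ_k$ is the zero section and $F=0$ by~\eqref{locconst}. Hence
$c(H)\ge\min H$.

\begin{Proposition}\label{below}
If the trivial class is missing between $k_0$ and $k_1$, then $k_1$ is
supercritical.
\end{Proposition}

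\begin{proof}
Let $\cK$ be the sheaf of Section~\ref{sFT} for the trivial class.

\smallskip
\noindent{\bf Claim 1.} {\it The section $\bu$ is not zero.}

Since $k_0>\min H$, there is a smooth function $\ell$ on an open set
$V\subset M$ with $H(d\ell)<k_0$ on $V$. Let $\beta\ge0$ be a non-zero
function with compact support in $V$, so small in $C^1$ that also
$H(d\ell+d\beta)<k_0$. Let $F_0$ be the constant sheaf on
$[-\ell-\beta\le t<-\ell\,]$. It is the kernel of
$\bk_{[t+\ell+\beta\ge0]}\to\bk_{[t+\ell\ge0]}$ and is supported over
$\supp\beta$. So $F_0\in\cT(M)$, $F_0\ne0$ and
$\msupp(F_0)\subset\hZ_{k_0}$. By Proposition~\ref{Kprop}(2), $u$
induces an isomorphism on $F_0$. Hence $u\ne0$ and $\bu\ne0$.

\smallskip
\noindent{\bf Claim 2.} {\it Some stalk of $\e^*\cK$ is not torsion.}

Let $B=\Ga_c(M;\e^*\cN)$. As $M$ is compact, we can regard $\bu$ as an
element of $\Hom(\one,B)$. By Proposition~\ref{Kprop}(3), $B$ is
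supported in $[t\ge0]$. So by~\eqref{hom} all the groups
$\Hom(\one,T_aB)$ with $a\ge0$ equal $H^0(\re;B)$, and the maps
$\tau_a$ between them are bijective. Thus $\tau_a\bu\ne0$ for all
$a\ge0$, and $B$ is not torsion. The claim follows from
Lemma~\ref{global}.

\smallskip
Let $y\in M$ be such that $\cK_{\e(y)}$ is not torsion. The map
$\partial_1:\partial_0^{-1}(y)\to M$ is the universal covering. Let $F$
be the direct image, with proper supports, of
$\cK|_{\partial_0^{-1}(y)}$. Locally $F$ is a direct sum of
non-characteristic restrictions of $\cK$. By
Proposition~\ref{Kprop}(1), $\msupp(F)\subset\hZ_{k_1}$. The stalk
$F_y$ has $\cK_{\e(y)}$ as a direct summand, so it is not torsion.
\end{proof}

\section{Levels above the critical value.}\label{sAbove}

\begin{Proposition}\label{above}
If a two-ended class $\a$ is missing between $k_0$ and $k_1$, then
$k_0$ is not supercritical.
\end{Proposition}

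\begin{proof}
Suppose that $F\in\cT(M)$ has $\msupp(F)\subset\hZ_{k_0}$ and that its
stalks are not torsion. Let $\cK$ and $\cN$ be the sheaves of
Section~\ref{sFT} for the class $\a$. Let $\varpi:X\to M$, $g$,
$X^\pm$, $K$ and $h_x$ be as in the definition of a two-ended class.
For $x\in X$ let $\iota(x)\in\cG$ be the projection of the class of
loops at $x$ determined by $g$. Then $\iota:X\to\cI_\a$ is a map of
coverings of $M$, hence a covering, and
$\partial_0\iota=\partial_1\iota=\varpi$.

We first let sections of $\cN$ act on $F$. By
Proposition~\ref{Kprop}(2) the morphism $F\to\cK\circ F$ has an
inverse. Since $\partial_1^!=\partial_1^*[n]$, this inverse is adjoint
to a morphism
$$
\mu:\cN*\partial_0^*F\longrightarrow\partial_1^*F.
$$
Given a map $c:Q\to\cG$ and a section $s\in\Hom_\infty(\one,c^*\cN)$,
define
$$
\widehat s=c^*\mu\circ(s*\id)\;\in\;
\Hom_\infty\big((\partial_0c)^*F,(\partial_1c)^*F\big).
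$$
The map $s\mapsto\widehat s$ is additive and commutes with pull-back in
$Q$. If $Q$ is a point, then $\nu(\widehat s\,)\le\nu(s)$.

\smallskip
\noindent{\bf Claim 1.} {\it The section $\bu$ of~\eqref{section} acts
as the identity of $F$.}

By the definition of $\mu$, the composition
$$
\e_!F=\e_!\one*\partial_0^*F\xrightarrow{\;u*\id\;}\cK*\partial_0^*F
\xrightarrow{\;\mu[n]\;}\partial_1^!F
$$
is adjoint to $\id_F$. Equivalently, the composition
$$
F\longrightarrow\e^!\cK*F\longrightarrow\e^!(\cK*\partial_0^*F)
\longrightarrow\e^!\partial_1^!F=F
$$
is the identity. The natural transformation $\e^*[-n]\to\e^!$ is
compatible with convolution. On $\cK$ it is the isomorphism used to
define $\bu$, and on $\partial_1^!F$ it is the identity of $F$. So the
last composition is $\widehat\bu$.

\smallskip
\noindent{\bf Claim 2.} {\it There is a section
$e\in\Hom_\infty(\one,\iota^*\cN|_K)$ such that, for each $x\in K$, the
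operator $\widehat e_x$ is the transport of $F$ along the loop
$\varpi\circ h_x$.}

Let $c:K\times[0,1]\to\cG$ send $(x,r)$ to the class of the path
$\varpi\circ h_x|_{[0,r]}$. Then
$$
c_0=\e\circ\varpi,\qquad c_1=\iota,\qquad
\partial_0c(x,r)=\varpi(x),\qquad\partial_1c(x,r)=\varpi(h_x(r)).
$$
The objects $\one$ and $\cN$ are Lipschitz. By (T1) the section
$\varpi^*\bu$ over $K\times\{0\}$ extends to a section $s$ of $c^*\cN$.
Let $e$ be its restriction to $r=1$. The operator $\widehat s$ is a
morphism from the object $(\partial_0c)^*F$, which is constant in $r$,
to $(\partial_1c)^*F$. By Claim~1 it is the identity over $r=0$. So it
is the morphism of Lemma~\ref{homotopy} for the homotopy
$\partial_1c$, and its value at $r=1$ is the transport.

\smallskip
By Proposition~\ref{Kprop}(3), $\Ga_c(X;\iota^*\cN)=0$. The
Mayer--Vietoris triangle of the closed covering $X=X^+\cup X^-$ then
shows that restriction to $K$ is an isomorphism
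$$
\Ga_c(X^+;\iota^*\cN)\oplus\Ga_c(X^-;\iota^*\cN)
\overset{\sim}\longrightarrow\Ga_c(K;\iota^*\cN).
$$
As $K$ is compact, $e$ is a morphism from $\one$ to the right hand
side. Hence there are $b^\pm\in\Hom_\infty(\one,\Ga_c(X^\pm;\iota^*\cN))$
with
$$
e=b^+|_K+b^-|_K.
$$
Each $b^\pm$ restricts to a section of $\iota^*\cN$ over every compact
subset of $X^\pm$. Over a smooth path $\ga$ in $X^\pm$ it therefore
gives an endomorphism of $(\varpi\ga)^*F$. By (T1),
\begin{equation}\label{intertwine}
P_{\varpi\ga}\circ\widehat b^{\,\pm}_{\ga(0)}
=\widehat b^{\,\pm}_{\ga(1)}\circ P_{\varpi\ga}.
\end{equation}

Let $\ga_0$ be a smooth loop in $K$ representing $g$, based at $x_0$.
Let $A=F_{\varpi(x_0)}$. In the ring $\Hom_\infty(A,A)$ consider
$$
P=\widehat e_{x_0},\qquad B^\pm=\widehat b^{\,\pm}_{x_0},
\qquad\text{so that}\qquad P=B^++B^-.
$$
By Claim~2 and (T2), $P$ is the transport along $\varpi\ga_0$. In
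particular it is invertible. Fix $a>0$ with $a>\nu(P^{-1})$.

\smallskip
\noindent{\bf Claim 3.} {\it $B^+$ and $B^-$ commute, and there is $C$
such that $\nu((B^\pm)^j)\le C-ja$ for all $j\ge0$.}

The loop $\ga_0$ lies in both $X^+$ and $X^-$. By~\eqref{intertwine},
$P$ commutes with $B^+$. Hence so does $B^-=P-B^+$.

Since $X^\pm$ is not compact, Lemma~\ref{decay} gives a point
$x^\pm\in X^\pm$ with $\nu(\widehat b^{\,\pm}_{x^\pm})\le-a$. Since
$X^\pm$ is connected, we can join $x_0$ to $x^\pm$ by a smooth path in
$X^\pm$. Let $U_\pm$ be the transport along its projection.
By~\eqref{intertwine},
$$
(B^\pm)^j=U_\pm^{-1}\,(\widehat b^{\,\pm}_{x^\pm})^j\,U_\pm .
$$
So we can take any $C$ larger than both numbers
$\nu(U_\pm)+\nu(U_\pm^{-1})$.

\smallskip
By Claim~3 and the binomial formula, $\nu(P^j)\le2C-ja$. As $A$ is not
torsion, Lemma~\ref{norm1} gives
$$
0=\nu(\id_A)\le\nu(P^j)+j\,\nu(P^{-1})\le2C-j\,\big(a-\nu(P^{-1})\big)
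$$
for all $j\ge1$. This is false for large $j$.
\end{proof}

\section{Periodic orbits and closed characteristics.}\label{sProofs}

\noindent{\bf Proof of Theorem~\ref{CV}:}
By Sard's theorem we may disregard the critical values of $H$.

If (1) fails, the trivial class is missing between some $k_0$ and $k_1$
with $\min H<k_0<k_1<c(H)$. By Proposition~\ref{below}, $k_1$ is
supercritical. This contradicts the definition of $c(H)$.

There are countably many free homotopy classes. So if (2) fails, some
two-ended class is missing between some $k_0$ and $k_1$ with
$c(H)<k_0<k_1$. Then $k_0$ is supercritical, which contradicts
Proposition~\ref{above}. \qed

\medskip

Theorem~\ref{AE} follows by taking the two items together.

\medskip

\noindent{\bf Proof of Corollary~\ref{EX}:}
We use Gottlieb's theorem~\cite{Got}: if $Y$ is an aspherical complex,
every central element of $\pi_1(Y)$ is the trace of a homotopy from
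$\id_Y$ to itself. On a manifold the homotopy can be taken smooth.

(1). Let $X=\tM/\Ga$ and let $g\ne1$ be central in $\Ga$. Gottlieb's
theorem gives the loops $h_x$ on all of $X$. Choose a compact connected
domain $K$ with smooth boundary which contains a loop representing $g$
and whose complement has at least two unbounded components. Let $V$ be
one of them, and put $X^+=K\cup V$, $X^-=X\setminus V$. So
$\varpi_*g$ is two-ended.

(2). Let $X$ be the covering of $M$ with fundamental group $\pi_1(N)$,
and let $K\subset X$ be the compact lift of $N$ which carries
$\pi_1(X)$. Every loop in $X$ is homotopic to a loop in the two-sided
hypersurface $K$, so its intersection number with $K$ is even. Hence
$K$ divides $X$ into two connected domains $X^\pm$. Since $K$ is
aspherical, there is a map $X\to K$ whose restriction to $K$ is
homotopic to the identity. So $[K]\ne0$ in $H_{n-1}(X;\bk)$, and
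neither $X^+$ nor $X^-$ is compact. Take a central element $g\ne1$ of
$\pi_1(K)$. Gottlieb's theorem gives the loops $h_x$ on $K$, and we
extend them to a product neighbourhood.

(3). Apply (2) to a circle $N$ in the surface, and multiply $X$,
$X^\pm$ and $K$ by the second factor.

(4). We use geometrization; see~\cite{AFW}. If $M$ is aspherical, then
it either contains an incompressible torus or is Seifert fibered. In
the second case a finite cover is a circle bundle over an orientable
surface of positive genus, and so contains an incompressible torus. In
both cases (2) applies. If $M$ is not aspherical, it is $S^2\times S^1$
or is finitely covered by $S^3$. These two manifolds are rationally
inessential, so almost existence holds for them by~\cite{FP}. It passes
to finite quotients, by lifting $H$. \qed

\medskip

\noindent{\bf Proof of Corollary~\ref{WC}:}
Since $n\ge2$, we have $H_{2n-1}(T^*M;\bk)=0$. So $\Si$ bounds a
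compact domain. Hence the leaves near $\Si$ of a stable tubular
neighbourhood are the regular levels $[H=k]$, $|k|<\delta$, of a proper
function $H$ which is bounded below. The conjugacies between their
characteristic foliations preserve free homotopy classes in $M$. Apply
Theorem~\ref{CV}, or Corollary~\ref{EX}, to these levels. \qed

\appendix

\section{Convex Hamiltonians.}\label{aConvex}

We prove Proposition~\ref{Mane}. Recall that $c_u(L)$ is the least $k$
such that $\int(L+k)\ge0$ along every contractible closed curve. By
\cite[Thm.~A]{CIPP} it is also the infimum of $\sup H(du)$ over all
smooth functions $u$ on $\tM$.

Let $k>c_u(L)$ and choose $u$ with $H(du)\le k$. Let $F$ be the direct
image on $M$, with proper supports, of $\bk_{[t+u\ge0]}$. Its
microsupport lies in $\hZ_k$. Its stalks are non-zero direct sums of
translates of $\one$, so they are not torsion. Hence $c(H)\le c_u(L)$.

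Conversely, let $F$ have microsupport in $\hZ_k$ and non-torsion
stalks. Let $\ga$ be a smooth contractible closed curve of period $T$,
and put $S(r)=\int_0^r\big(L(\ga,\dot\ga)+k\big)$. Since
$p\cdot v\le L(x,v)+H(x,p)$, the microsupport of $\ga^*F$ lies in
$[\si\le\eta\,S'(r)]$, where $\si$ is dual to $r$. Let $E$ be the image
of $\ga^*F$ under $(r,t)\mapsto(r,t+S(r))$. Then
$\msupp(E)\subset[\si\le0]$ and $E_r=T_{S(r)}F_{\ga(r)}$.

Let $q$ be the projection of $[0,T]$ to a point. By the microlocal
cut-off lemma \cite[5.2.3]{KS}, the restriction
$q_!(E|_{[0,T]})\to E_0$ is an isomorphism. So the identity of $E_0$
extends to a morphism $q^*E_0\to E|_{[0,T]}$. In $\cT_\infty([0,T])$ we
have $E\simeq\ga^*F$ canonically, and this morphism is the one of
Lemma~\ref{homotopy}. Thus the transport along $\ga$ is represented by
a morphism $F_{\ga(0)}\to T_{S(T)}F_{\ga(0)}$. By (T2) the transport is
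the identity. Lemma~\ref{norm1} gives $S(T)\ge0$. Hence $k\ge c_u(L)$.
\qed

\section{A class without periodic orbits above the critical
value.}\label{aEx}

Suppose that $M$ has no contractible closed geodesics. Suppose also
that it has a connected double cover $M'$ with a nowhere vanishing
closed 1-form $\theta$ whose sign is changed by the deck involution.
One example is the flat Klein bottle. Another is a hyperbolic
3-manifold made of two twisted interval bundles glued along their
boundaries; then $M'$ fibers over the circle and $\theta$ is the
pull-back of the angle form.

Let $0<r<\min|\theta|$. The set $[\,|p-\theta|\le r\,]\subset T^*M'$ is
disjoint from its image under the deck involution. So it embeds
symplectically into $T^*M$. Define $H=|p-\theta|^2$ on its image, and
extend $H$ to a proper function which is larger than $r^2$ elsewhere.

Translation by $\theta$ is symplectic. So for $0<k<r^2$ the periodic
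orbits on $[H=k]$ project to the images in $M$ of the closed geodesics
of $M'$. None of them is contractible, and Theorem~\ref{CV}(1) gives
$c(H)=0$. Yet these levels have no periodic orbit in any class that
does not lift to $M'$. Hence the restriction to two-ended classes in
Theorem~\ref{CV}(2) cannot be dropped.

\begin{thebibliography}{99}

\bibitem{Open} B. Albach, J.-F. Barraud, M. Bialy, J. Bimmermann et
al., \emph{Open problems in billiards and quantitative symplectic
geometry}, arXiv:2602.12896.

\bibitem{AFO} P. Albers, U. Frauenfelder, A. Oancea, \emph{Local
systems on the free loop space and finiteness of the Hofer--Zehnder
capacity}, Math. Ann. 367 (2017).

\bibitem{AFW} M. Aschenbrenner, S. Friedl, H. Wilton,
\emph{3-manifold groups}, European Mathematical Society, 2015.

\bibitem{BDHO} J.-F. Barraud, M. Damian, V. Humili\`ere, A. Oancea,
\emph{Floer homology with DG coefficients. Applications to cotangent
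bundles}, arXiv:2404.07953.

\bibitem{BPS} P. Biran, L. Polterovich, D. Salamon, \emph{Propagation
in Hamiltonian dynamics and relative symplectic homology}, Duke Math.
J. 119 (2003).

\bibitem{Chiu} S.-F. Chiu, \emph{Nonsqueezing property of contact
balls}, Duke Math. J. 166 (2017).

\bibitem{CFP} K. Cieliebak, U. Frauenfelder, G. P. Paternain,
\emph{Symplectic topology of Ma\~n\'e's critical values}, Geom. Topol.
14 (2010).

\bibitem{Con} G. Contreras, \emph{The Palais--Smale condition on
contact type energy levels for convex Lagrangian systems}, Calc. Var.
Partial Differential Equations 27 (2006).

\bibitem{CIPP} G. Contreras, R. Iturriaga, G. P. Paternain,
M. Paternain, \emph{Lagrangian graphs, minimizing measures and
Ma\~n\'e's critical values}, Geom. Funct. Anal. 8 (1998).

\bibitem{FP} U. Frauenfelder, A. Pajitnov, \emph{Finiteness of
$\pi_1$-sensitive Hofer--Zehnder capacity and equivariant loop space
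homology}, J. Fixed Point Theory Appl. 19 (2017).

\bibitem{Got} D. H. Gottlieb, \emph{A certain subgroup of the
fundamental group}, Amer. J. Math. 87 (1965).

\bibitem{GKS} S. Guillermou, M. Kashiwara, P. Schapira, \emph{Sheaf
quantization of Hamiltonian isotopies and applications to
nondisplaceability problems}, Duke Math. J. 161 (2012).

\bibitem{GS} S. Guillermou, P. Schapira, \emph{Microlocal theory of
sheaves and Tamarkin's non displaceability theorem}, in Homological
mirror symmetry and tropical geometry, Springer, 2014.

\bibitem{HV} H. Hofer, C. Viterbo, \emph{The Weinstein conjecture in
cotangent bundles and related results}, Ann. Scuola Norm. Sup. Pisa 15
(1988).

\bibitem{HZ} H. Hofer, E. Zehnder, \emph{Symplectic invariants and
Hamiltonian dynamics}, Birkh\"auser, 1994.

\bibitem{Irie} K. Irie, \emph{Hofer--Zehnder capacity of unit disk
cotangent bundles and the loop product}, J. Eur. Math. Soc. 16 (2014).

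\bibitem{KS} M. Kashiwara, P. Schapira, \emph{Sheaves on manifolds},
Springer, 1990.

\bibitem{KSZ} C. Kuo, V. Shende, B. Zhang, \emph{On the Hochschild
cohomology of Tamarkin categories}, arXiv:2312.11447.

\bibitem{RS} M. Robalo, P. Schapira, \emph{A lemma for microlocal sheaf
theory in the $\infty$-categorical setting}, Publ. Res. Inst. Math.
Sci. 54 (2018).

\bibitem{Sch} F. Schlenk, \emph{Applications of Hofer's geometry to
Hamiltonian dynamics}, Comment. Math. Helv. 81 (2006).

\bibitem{Str} M. Struwe, \emph{Existence of periodic solutions of
Hamiltonian systems on almost every energy surface}, Bol. Soc. Brasil.
Mat. 20 (1990).

\bibitem{Tam} D. Tamarkin, \emph{Microlocal condition for
non-displaceability}, in Algebraic and analytic microlocal analysis,
Springer, 2018.

\bibitem{Tau} C. H. Taubes, \emph{The Seiberg--Witten equations and the
Weinstein conjecture}, Geom. Topol. 11 (2007).

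\bibitem{Vit} C. Viterbo, \emph{Functors and computations in Floer
homology with applications, I}, Geom. Funct. Anal. 9 (1999).

\bibitem{Web} J. Weber, \emph{Noncontractible periodic orbits in
cotangent bundles and Floer homology}, Duke Math. J. 133 (2006).

\end{thebibliography}

\end{document}
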